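\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\gp}{gp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\N}{N}
\newcommand{\Lat}{\mathrm{L}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\mm}{\mathfrak m}
\let\epsilon=\varepsilon
\let\phi=\varphi

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Retracts of polytopal algebras are polytopal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13F65, 14M25; Secondary 52B20}
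\keywords{Polytopal algebra, retract, affine semigroup ring, Cox ring}

\begin{abstract}
We prove the two conjectures of Bruns and Gubeladze on graded retractions of
polytopal algebras, over every field and without a normality hypothesis. Every
graded retract of a polytopal algebra is polytopal, and every retraction of
codimension $1$ has a conjugate that factors through a facet projection or a
lattice fibration. More generally, the class of positively graded affine
semigroup rings is closed under graded retracts.

We also give a normal form for arbitrary homomorphisms of polytopal algebras and
prove the tameness conjecture of the same authors.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field and $P\subset\RR^n$ a lattice polytope, with set of lattice
points $\Lat_P$. The vectors $(x,1)$, $x\in\Lat_P$, generate a semigroup
$S_P\subset\ZZ^{n+1}$. Its semigroup ring $k[P]=k[S_P]$, graded by the last
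coordinate, is the \emph{polytopal algebra} of $P$ \cite{BGT}. Polytopal
algebras and their graded homomorphisms form a category $\Pol_k$. Unimodular
simplices give polynomial rings, so $\Pol_k$ contains the category of
finite-dimensional vector spaces, and one may ask how much of linear algebra
survives in it.

Bruns and Gubeladze answered this question for automorphisms in \cite{BG1}. In
\cite{BG2} they turned to \emph{retractions}, the idempotent graded
endomorphisms, whose images are called \emph{retracts}. Two kinds of retractions
can be seen in the polytope. One can set all lattice points outside a face equal
to zero, and one can project $P$ onto a cross section so that lattice points go
to lattice points. The second construction is called a lattice fibration. They
proposed the following statements.
\medskip

\noindent{\bf Conjecture A.} \emph{Every retract of a polytopal algebra is
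isomorphic to a polytopal algebra.}
\medskip

\noindent{\bf Conjecture B.} \emph{If a retraction of $k[P]$ lowers the Krull
dimension by $1$, then a conjugate of it under a graded automorphism factors
through the projection onto a facet or through a lattice fibration of
codimension $1$.}
\medskip

For algebraically closed $k$ they proved Conjecture A for retracts of Krull
dimension at most $2$ and for tensor factors of normal polytopal algebras
\cite[Theorems 2.2 and 3.1]{BG2}. They proved Conjecture B for polygons, for
retracts with a suitable torus action, and for retractions that have a
\emph{base} \cite[Theorems 8.1, 7.5, 7.2 and 7.3]{BG2}. A base of $h$ is a cross
section $Q$ of $P$ which is a lattice polytope and for which $h$ maps $k[Q]$
isomorphically onto $\Img(h)$. Epstein and Nguyen \cite{EN} later established
the analogue of Conjecture A for Stanley--Reisner rings, and conjectured it for
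all quotients of polynomial rings by monomial ideals.

In \cite{BG3} Bruns and Gubeladze stated a \emph{tameness conjecture} for all
morphisms of $\Pol_k$ and verified it when the source is a Veronese subalgebra
of a polynomial ring. Erlandsson \cite{Er} showed that the class of source
polytopes for which it holds is closed under joins, multiples and products. We
know of no further progress on these conjectures.

In this paper we prove all of them. The field $k$ is arbitrary, and no polytope
or semigroup is assumed to be normal.
\begin{itemize}
\item[(1)] Every retract of a positively graded affine semigroup ring is an
affine semigroup ring (Theorem \ref{semigroup}). A lemma used in the proof
settles the conjecture of Epstein and Nguyen (Lemma \ref{minor}).
\item[(2)] Every retraction of $k[P]$ has a base, so Conjecture A holds (Theorem
\ref{based}). Up to isomorphism, the retracts of $k[P]$ are exactly those
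obtained by projecting onto a face and then applying a lattice fibration of that
face (Corollary \ref{list}).
\item[(3)] Over any commutative ring of coefficients, retracts of polytopal
algebras are polytopal locally in the Zariski topology (Corollary \ref{rings}).
\item[(4)] Conjecture B holds (Theorem \ref{codimone}).
\item[(5)] Every morphism of $\Pol_k$ is a monomial map, followed by a product
of elementary automorphisms, followed by a face projection (Theorem
\ref{normalform}). The tameness conjecture holds (Theorem \ref{tame}).
\end{itemize}
The restriction on the codimension in (4) is necessary \cite[Example 5.2]{BG2}.
Statements (2) and (5) describe what is true in every codimension.

The main step is to cover a retraction of a semigroup ring by a retraction of a
polynomial ring. This is modeled on the homogeneous coordinate ring of Cox
\cite{Cox}. The lifting of morphisms to such rings was studied by Berchtold
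\cite{Be}, who applied it to isomorphisms of toric varieties, and by Brown and
Buczy\'nski \cite{BB}. In general a morphism has no polynomial lifting. We
therefore attach the variables not to the facets of $P$, but to the prime
divisors \emph{of the retract} along which the images of the monomials vanish.
With this choice a lifting exists. A nonzero principal minor of its linear part
then selects a face of $P$ on which the retraction is monomial.
\bigskip

\noindent\emph{Conventions and terminology.}\enspace
For the standard facts on affine semigroup rings see \cite[Chapter 6]{BH}.
Results of \cite{BG2} are numbered as in the arXiv version.

An \emph{affine semigroup} $S$ is a finitely generated submonoid of a lattice,
and $\gp(S)$ is the group it generates. We call $S$ \emph{graded} if it is
equipped with a homomorphism $\deg:S\to\ZZ_+$ that vanishes only at $0$. Then
$k[S]$ is a graded algebra with finite-dimensional components and $k[S]_0=k$.
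Retractions are always graded. The \emph{codimension} of a retraction $h$ of $A$
is $\dim A-\dim\Img(h)$.

The elements of $\gp(S)$ are the \emph{terms} of $k[\gp(S)]$, and their scalar
multiples are \emph{monomials}. Terms are multiplied in the ring and added in
the lattice. A homomorphism of semigroups and the maps it induces on groups and
on algebras are denoted by the same letter. An algebra homomorphism is
\emph{monomial} if it sends terms to monomials, possibly zero. A \emph{toric
automorphism} has the form $s\mapsto c(s)s$ with a homomorphism $c:S\to k^*$.
The \emph{Newton polytope} $\N(f)$ of a Laurent polynomial $f\ne0$ is the convex
hull of its terms. It satisfies $\N(fg)=\N(f)+\N(g)$.

A \emph{face} of $S$ is a submonoid $F$ such that $s+t\in F$ with $s,t\in S$
forces $s,t\in F$. The \emph{face projection} $\pi_F:k[S]\to k[F]$ fixes the
terms in $F$ and kills the others. If $f$ is a homomorphism from $k[S]$ to a
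domain, then the terms not killed by $f$ form a face $G$, and $f=f\pi_G$.

We identify $x\in\Lat_P$ with $(x,1)\in S_P$. The empty polytope is allowed,
with $k[\emptyset]=k$. The faces of $S_P$ are then the semigroups $S_F$ of the
faces $F$ of $P$. Lattice polytopes are isomorphic if their semigroups are. In
particular, a nonempty $P$ is isomorphic to a polytope in $\RR^{\dim P}$ whose
semigroup generates $\ZZ^{\dim P+1}$.

\section{Retracts of semigroup rings}

Every retract of a graded affine semigroup ring is generated by the images of
the terms in one face, and these images satisfy only binomial relations.

\begin{theorem}\label{semigroup}
Let $S$ be a graded affine semigroup and $h$ a retraction of $k[S]$ with image
$B$. Then $S$ has a face $F$ with the following properties.
\begin{itemize}
\item[(a)] The map $h\pi_F$ restricts to an automorphism of $B$.
\item[(b)] There are a graded affine semigroup $S'$, a degree preserving
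surjective homomorphism $v:F\to S'$, a toric automorphism $\tau$ of $k[F]$ and a
graded isomorphism $\beta:k[S']\to B$ such that $h\tau=\beta v$ on $k[F]$.
\end{itemize}
In particular, $B$ is an affine semigroup ring.
\end{theorem}

The following proposition reduces the theorem to a question about polynomial
rings.

\begin{proposition}\label{lift}
In the situation of Theorem \ref{semigroup}, suppose that $h$ kills no term.
Then there are a polynomial ring $R=k[X_1,\dots,X_n]$ whose variables have
positive rational degrees, a retraction $\eta$ of $R$, and a graded homomorphism
\[
\psi:k[S]\to R,\qquad \psi(s)=c(s)X^{v(s)},
\]
given by homomorphisms $c:S\to k^*$ and $v:S\to\ZZ_+^n$, such that
$\eta\psi=\psi h$ and $\psi$ is injective on $B$.
\end{proposition}

\begin{proof}
We may assume $S\neq0$. Let $K$ be the field of fractions of $B$.
\smallskip

\noindent\emph{Step 1: reduction to normal $B$.}
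We argue as in the proof of \cite[Theorem 2.2]{BG2}. The normalization of $k[S]$
is $k[\bar S]$, where the graded affine semigroup $\bar S$ consists of the
elements of $\gp(S)$ with a positive multiple in $S$. This ring contains the
normalization $\bar B$ of $B$. Since $h$ kills no term, it extends to
$\bar h:k[\gp(S)]\to K$. For $s\in\bar S$ a power of $\bar h(s)$ lies in $B$, so
$\bar h(s)\in\bar B$. As a quotient of homogeneous elements, $\bar h(s)$ is
homogeneous, of degree $\deg s$. For $b\in\bar B$ choose $0\ne b'\in B$ with
$b'b\in B$. Then $b'\bar h(b)=\bar h(b'b)=b'b$, so $\bar h(b)=b$.

Thus $\bar h$ is a retraction of $k[\bar S]$ with image $\bar B$, and it kills no
term. The proposition for $\bar h$ gives the proposition for $h$ by restriction.
From now on we assume that $B$ is normal.
\smallskip

\noindent\emph{Step 2: the ring $R$ and the map $\psi$.}
Let $U\subset K^*$ be the group of quotients of nonzero homogeneous elements of
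$B$. The divisor $\dv(u)=\sum_\pp\ord_\pp(u)\,\pp$ of $u\in U$ involves only
graded prime ideals of height $1$. Below, $\pp$ and $\qq$ always denote such
ideals. By normality, $\dv(u)\ge0$ if and only if $u\in B$. Hence $\dv(u)=0$ if
and only if $u\in k^*$.

Since $S$ is finitely generated, only finitely many primes $\pp_1,\dots,\pp_n$
occur in the divisors of the elements $h(s)$, $s\in S$. We identify $a\in\ZZ^n$
with the divisor $\sum a_i\pp_i$, so that $\pp_i$ becomes the unit vector $e_i$.
Put
\[
\Lambda=\ZZ^n\cap\dv(U),\qquad \Lambda_+=\Lambda\cap\ZZ_+^n .
\]
The group $\Lambda$ is free, so there is a homomorphism $\Lambda\to U$,
$a\mapsto u^a$, with $\dv(u^a)=a$. Let $v(s)=\dv h(s)\in\Lambda_+$. Then
\[
h(s)=c(s)\,u^{v(s)},\qquad s\in S,
\]
for a homomorphism $c:S\to k^*$. This defines $R$ and $\psi$. Note that $n\ge1$,
because $h(s)$ is a nonunit for $s\neq0$. Moreover, $\Lambda$ contains a vector
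$a^*$ with all coordinates positive, namely the image under $v$ of the sum of
the generators of $S$.

The linear form $a\mapsto\deg u^a$ is positive on $\Lambda_+\setminus\{0\}$. Its
kernel $\Lambda_0\subset\Lambda$ therefore spans a subspace of $\QQ^n$ that meets
$\QQ_+^n$ only in $0$. By Gordan's theorem of the alternative, $\Lambda_0$ is
orthogonal to a vector $\omega\in\QQ^n$ with positive coordinates. On $\Lambda$
the form $\langle\omega,a\rangle$ is a multiple of $\deg u^a$, and evaluation at
$a^*$ shows that the factor is positive. We scale $\omega$ so that the factor is
$1$, and set $\deg X_i=\omega_i$. Then $\deg X^a=\deg u^a$ for $a\in\Lambda$, and
$\psi$ is graded.

Finally, let
\[
\epsilon:k[\Lambda]\to K,\qquad \epsilon(X^a)=u^a .
\]
We have $\psi(k[S])\subset k[\Lambda_+]$, $\epsilon(k[\Lambda_+])\subset B$ and
$\epsilon\psi=h$. In particular $\epsilon\psi(b)=b$ for $b\in B$, so $\psi$ is
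injective on $B$.
\smallskip

\noindent\emph{Step 3: factorization of forms.}
By a \emph{form} we mean a nonzero element of $R$ that is homogeneous for the
natural grading by $\ZZ^n/\Lambda_0$. Equivalently, its terms have the same
degree and their exponents are congruent modulo $\Lambda$. If $b\in B$ is
nonzero and homogeneous, then $\psi(b)$ is a form.

The grading group may have torsion, so the irreducible factors of a form need
not be forms. However, the greatest common divisor of two forms $f,g$ is a form.
Indeed, their least common multiple $l$ generates the homogeneous ideal
$fR\cap gR$. Each homogeneous component of $l$ is thus divisible by $l$. Its
ordinary total degree is at most that of $l$, so it is a scalar multiple of $l$.
Hence $l$ is a form. A polynomial which is a quotient of two forms is a form, and
this applies to $fg/l$.

Call a nonconstant form \emph{indecomposable} if it is not a product of two
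nonconstant forms. By the preceding paragraph, two indecomposable forms are
either proportional or coprime in $R$. Consequently every form has a
factorization into indecomposable forms, unique up to order and scalars.
\smallskip

\noindent\emph{Step 4: the divisor of a form.}
Let $f$ be a form, and let $a\in\ZZ^n$ be congruent to its exponents modulo
$\Lambda$. Then $\epsilon(X^{-a}f)$ is either $0$ or an element of $U$ of degree
$\deg f-\deg X^a$. In the second case we call $f$ \emph{admissible} and put
\[
\delta(f)=a+\dv\epsilon(X^{-a}f).
\]
Neither admissibility nor $\delta(f)$ depends on the choice of $a$. We need three
properties.
\begin{itemize}
\item[(i)] A product $fg$ of forms is admissible if and only if both factors
are, and then $\delta(fg)=\delta(f)+\delta(g)$.
\item[(ii)] If $b\in B$ is nonzero and homogeneous, then $\psi(b)$ is admissible
and $\delta(\psi(b))=\dv(b)$.
\item[(iii)] For admissible $f$ one has $\delta(f)\ge0$, and $\delta(f)=0$ only
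if $f$ is constant.
\end{itemize}
Property (i) is clear, and for (ii) take $a=0$. For (iii), observe that
$\epsilon(X^{-a}f)$ is a linear combination of elements $u^{a'-a}$ with
$a'\in\ZZ^n_+$, each of which has divisor $\ge-a$. If $\delta(f)=0$, then
$a\in\Lambda$, and we may take $a=0$. Then $\epsilon(f)\in k^*$, so $\deg f=0$
and $f$ is constant.
\smallskip

\noindent\emph{Step 5: prime divisors of $B$ are represented by forms.}
Write $\sim$ for equality up to a factor in $k^*$. We claim that there are
admissible forms $f_\pp$ such that
\begin{equation}\label{factor}
\delta(f_\pp)=\pp\qquad\text{and}\qquad
\psi(b)\sim\prod_\pp f_\pp^{\,\ord_\pp(b)}
\end{equation}
for all nonzero homogeneous $b\in B$.

For each $\pp$ choose a homogeneous $t_\pp\in B$ with $\ord_\pp(t_\pp)=1$. Let
$g$ run through the admissible indecomposable forms up to scalars, and let
$m_g(b)$ be the multiplicity of $g$ in $\psi(b)$. By (i) and (ii),
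\[
\psi(b)\sim\prod_g g^{m_g(b)},\qquad \dv(b)=\sum_g m_g(b)\,\delta(g).
\]
By (iii) we can choose for each $g$ a prime $\pp(g)$ occurring in $\delta(g)$.
Fix $g$ and put $\pp=\pp(g)$. All divisors in the last sum are effective, so
$m_g(b)=0$ whenever $b\notin\pp$. For general $b$, with $r=\ord_\pp(b)$, there is
an equation
\[
b'b=b''t_\pp^{\,r},\qquad b',b''\in B\setminus\pp .
\]
Replace $b'$ by a homogeneous component outside $\pp$, and $b''$ by the
corresponding component. The equation persists, and it shows that the new $b''$
still lies outside $\pp$. Since $m_g$ is additive, we obtain
$m_g(b)=\ord_\pp(b)\,m_g(t_\pp)$.

The second formula in \eqref{factor} therefore holds for the finite products
\[
f_\pp=\prod_{g:\ \pp(g)=\pp}g^{\,m_g(t_\pp)} .
\]
Applying $\delta$ to it gives $\dv(b)=\sum_\pp\ord_\pp(b)\,\delta(f_\pp)$. If
$\qq\ne\pp$, then a homogeneous $b\in\pp\setminus\qq$ shows that $\qq$ does not
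occur in $\delta(f_\pp)$. Thus every $\delta(f_\pp)$ is a multiple of $\pp$, and
the choice $b=t_\pp$ yields $\delta(f_\pp)=\pp$.
\smallskip

\noindent\emph{Step 6: the retraction $\eta$.}
Put $f_i=f_{\pp_i}$. Since $\delta(f_i)=e_i$, the exponents of $f_i$ are
congruent to $e_i$ modulo $\Lambda$, and $\epsilon(X_i^{-1}f_i)\in k^*$. In
particular $\deg f_i=\deg X_i$. Scale $f_i$ so that
\[
\epsilon(X_i^{-1}f_i)=1,
\]
and define a graded endomorphism $\eta$ of $R$ by $\eta(X_i)=f_i$.

For $a\in\Lambda_+$, formula \eqref{factor} gives
$\psi(u^a)\sim\prod f_i^{a_i}=\eta(X^a)$. The map $\epsilon$ sends both sides to
$u^a$, so they are equal. Hence
\[
\eta=\psi\epsilon\quad\text{on }k[\Lambda_+],
\]
and $\eta\psi=\psi\epsilon\psi=\psi h$. Furthermore, the elements
$X^{a^*-e_i}f_i$ and $X^{a^*}$ of $k[\Lambda_+]$ have the same image under
$\epsilon$, and therefore under $\eta$. Cancelling the nonzero factor
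$\eta(X^{a^*-e_i})$, we get $\eta(f_i)=f_i$. Thus $\eta^2=\eta$.
\end{proof}

It is well known that a graded retract of a polynomial ring is a polynomial ring.
We need a more precise statement, which holds equally for monomial quotients.
Let $A=k[X_1,\dots,X_n]/I$, where the variables have positive rational degrees
and $I$ is a proper ideal generated by terms. For $J\subset\{1,\dots,n\}$ let
$A_J$ be the subalgebra generated by the $X_j$, $j\in J$. Setting the other
variables equal to zero defines a retraction $\pi_J:A\to A_J$.

\begin{lemma}\label{minor}
Let $\eta$ be a retraction of $A$ with image $D$. Then there is a set $J$ for
which both $\eta:A_J\to D$ and $\pi_J:D\to A_J$ are isomorphisms.
\end{lemma}

\begin{proof}
We may assume that $I$ contains no variable. For a positively graded algebra $C$
with irrelevant maximal ideal $\mm$, put $V(C)=\mm/\mm^2$. The variables form a
basis of $V(A)$, and $\eta$ acts on this space by an idempotent matrix $E$. Since
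$D$ is a retract, $V(D)$ is identified with the image of $E$. Let $r$ be its
dimension. The characteristic polynomial of $E$ is $t^{n-r}(t-1)^r$, so the
principal $r\times r$ minors of $E$ add up to $1$. Choose a nonzero one, with
index set $J$.

Consider the maps
\[
A_J\xrightarrow{\ \eta\ }D\xrightarrow{\ \pi_J\ }A_J .
\]
Applying $V$, we get two maps between $r$-dimensional spaces. The determinant of
their composite is the chosen minor, so both are bijective. By the graded
Nakayama lemma both algebra homomorphisms are surjective. Their composite is a
surjective graded endomorphism of $A_J$, hence bijective in every degree. It
follows that both are isomorphisms.
\end{proof}

Since $A_J$ is again defined by monomial relations, the lemma proves the
conjecture of Epstein and Nguyen, and it contains their theorem on
Stanley--Reisner rings \cite{EN}.

\begin{proof}[Proof of Theorem \ref{semigroup}]
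Let $G$ be the face formed by the terms that $h$ does not kill. Since $h=h\pi_G$,
the map $h'=\pi_Gh|_{k[G]}$ is a retraction of $k[G]$ with image $B'=\pi_G(B)$,
and $h:B'\to B$ is inverse to $\pi_G:B\to B'$. Moreover $hh'=h$ on $k[G]$. Thus
$h'$ kills no term, and a face of $G$ satisfying (a) and (b) for $h'$ satisfies
them for $h$. We may therefore assume $G=S$.

Take $R$, $\psi$, $\eta$ from Proposition \ref{lift} and put $D=\Img(\eta)$. The
equation $\eta\psi=\psi h$ shows that $\psi(B)\subset D$. Choose $J$ by Lemma
\ref{minor} and set
\[
F=\{s\in S\mid v(s)_i=0\text{ for all }i\notin J\}.
\]
This is a face of $S$, and $\psi\pi_F=\pi_J\psi$. Consequently
\[
\psi\circ(h\pi_F)=\eta\pi_J\psi .
\]
The right hand side is injective on $B$, because $\psi$ embeds $B$ into $D$ and
$\eta\pi_J$ is an automorphism of $D$. Hence $h\pi_F$ is an injective graded
endomorphism of $B$. The components of $B$ are finite-dimensional, and (a)
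follows. In particular $h(k[F])=B$.

Now restrict the equation $\psi h=\eta\psi$ to $k[F]$. The map $\psi$ is
injective on $B$, and $\eta$ is injective on $R_J\supset\psi(k[F])$. Therefore
$h$ and $\psi$ have the same kernel on $k[F]$. The image $\psi(k[F])$ is the
semigroup ring of $S'=v(F)$. So there is a graded isomorphism $\beta:k[S']\to B$
with $h=\beta\psi$ on $k[F]$, and (b) holds with $\tau(s)=c(s)^{-1}s$.
\end{proof}

\begin{remark}
The grading cannot be omitted from Theorem \ref{semigroup}. In positive
characteristic Gupta \cite{Gup} found algebras $B$ which are not polynomial rings
although $B[X]\cong k[X_1,\dots,X_4]$. Such a $B$ is an ungraded retract of a
polynomial ring, is regular, and has only constant units. An affine semigroup
ring with the last two properties is a polynomial ring.
\end{remark}

\section{Existence of bases}

Let $F$ be a lattice polytope. Suppose that $\rho$ is the projection of the
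affine hull of $F$ onto an affine subspace $H$ along a linear subspace $W$, and
that $\rho(\Lat_F)\subset\Lat_F$. Following \cite[\S5]{BG2}, we call $(F,H,W)$ a
\emph{lattice fibration} of codimension $\dim W$. Its \emph{base polytope}
$Q=\rho(F)=F\cap H$ is a lattice polytope with $\Lat_Q=\rho(\Lat_F)$, and $\rho$
induces a retraction
\[
\rho_{(F,H,W)}:k[F]\to k[Q].
\]
We allow the trivial fibration with $Q=F$, also when $F$ is empty. The next
theorem contains Conjecture A.

\begin{theorem}\label{based}
Let $h$ be a retraction of $k[P]$. Then there are a face $F$ of $P$, a lattice
fibration $(F,H,W)$ with base polytope $Q$, and a toric automorphism $\tau$ of
$k[F]$ such that
\begin{itemize}
\item[(a)] $h$ maps $k[Q]$ isomorphically onto $\Img(h)$;
\item[(b)] $h\tau=h\tau\rho_{(F,H,W)}$ on $k[F]$.
\end{itemize}
In particular, $Q$ is a base of $h$, and $\Img(h)$ is a polytopal algebra.
\end{theorem}

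In view of Theorem \ref{semigroup}, it remains to turn a splitting of semigroup
rings into a splitting of semigroups. For this we factor the images of the terms
in a Laurent polynomial ring. The same device is used in
\cite[Proposition 8.2]{BG2} and \cite[\S3]{Er}.

\begin{lemma}\label{ufd}
Let $S$ be an affine semigroup, $M$ a lattice, and $f:k[S]\to k[M]$ a
homomorphism that kills no term. Then there are prime elements
$\phi_1,\dots,\phi_r$ of $k[M]$, nonzero homomorphisms $w_l:S\to\ZZ_+$, and
homomorphisms $\gamma:S\to k^*$ and $\mu:S\to M$ such that, for all $s\in S$,
\[
f(s)=\gamma(s)\mu(s)\prod_{l=1}^r\phi_l^{\,w_l(s)},\qquad
\N(f(s))=\mu(s)+\sum_{l=1}^r w_l(s)\N(\phi_l).
\]
Each $\phi_l$ may be replaced by any of its associates.
\end{lemma}

\begin{proof}
The ring $k[M]$ is factorial and has unit group $k^*\times M$. Let the $\phi_l$
represent the primes that divide the images of the finitely many generators of
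$S$. By uniqueness of factorization, $w_l$, $\gamma$ and $\mu$ are homomorphisms.
\end{proof}

\begin{lemma}\label{split}
Let $v:S\to S'$ be a homomorphism of affine semigroups, and let
$\sigma:k[S']\to k[S]$ be a $k$-algebra homomorphism with $v\sigma=1$. Then there
is a homomorphism $j:S'\to\gp(S)$ such that $v(j(m))=m$ and
$j(m)\in\N(\sigma(m))$ for all $m\in S'$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{ufd} to $\sigma$, with $M=\gp(S)$. In $k[\gp(S')]$ we obtain
\[
m=\gamma(m)\,v(\mu(m))\prod_l v(\phi_l)^{w_l(m)},\qquad m\in S'.
\]
Since $w_l\neq0$, the element $v(\phi_l)$ divides a unit. So it is a nonzero
multiple of a single term $m_l$. At least one term $s_l$ of $\phi_l$ must satisfy
$v(s_l)=m_l$. Put
\[
j(m)=\mu(m)+\sum_l w_l(m)s_l .
\]
The first display gives $v(j(m))=m$, and the formula for the Newton polytope in
Lemma \ref{ufd} gives $j(m)\in\N(\sigma(m))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{based}]
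Put $B=\Img(h)$. Theorem \ref{semigroup} provides a face $F$ of $P$, an
automorphism $\theta=h\pi_F|_B$ of $B$, and maps $v:S_F\to S'$, $\tau$, $\beta$
with $h\tau=\beta v$. If $F$ is empty, then $B=k$ and there is nothing to prove.
Otherwise consider the graded homomorphism
\[
\sigma=\tau^{-1}\pi_F\theta^{-1}\beta:k[S']\to k[F].
\]
We have $\beta v\sigma=h\pi_F\theta^{-1}\beta=\beta$, so $v\sigma=1$. Let $j$ be
given by Lemma \ref{split}.

If $m\in S'$ has degree $1$, then $\sigma(m)$ is a linear combination of lattice
points of $F$. Hence the lattice point $j(m)\in\N(\sigma(m))$ belongs to
$\Lat_F$. As $S'$ is generated in degree $1$, it follows that $\rho=jv$ is an
idempotent endomorphism of $S_F$ that maps $\Lat_F$ into itself. Its linear
extension restricts to an affine projection of the affine hull of $F$. This
projection defines a lattice fibration $(F,H,W)$ whose base polytope satisfies
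$S_Q=j(S')$.

The map $v:S_Q\to S'$ is bijective, so $h\tau=\beta v$ maps $k[Q]$
isomorphically onto $B$. Since $\tau(k[Q])=k[Q]$, this proves (a). Assertion (b)
follows from $v\rho=v$.
\end{proof}

\begin{corollary}\label{list}
A graded $k$-algebra is isomorphic to a retract of $k[P]$ if and only if it is
isomorphic to $k[Q]$, where $Q$ is the base polytope of a lattice fibration of a
face of $P$.
\end{corollary}

\begin{proof}
One implication is Theorem \ref{based}. For the other use the retraction
$\rho_{(F,H,W)}\pi_F$.
\end{proof}

Thus the retracts of $k[P]$ are described by a finite list of polytopes that does
not depend on $k$. A graded tensor factor is a retract, so the corollary also
removes the normality hypothesis from \cite[Theorem 3.1]{BG2}.

A base is a combinatorial object, and so it can be lifted from a residue field.
This gives the polytopal version of the local freeness of finitely generated
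projective modules.

\begin{corollary}\label{rings}
Let $A$ be a commutative ring and $h$ an $A$-algebra retraction of
$A[P]=A[S_P]$ with image $B$. For every prime ideal $\pp$ of $A$ there are
$a\in A\setminus\pp$ and a lattice polytope $Q\subset P$ such that $h$ induces an
isomorphism $A_a[Q]\to B_a$.
\end{corollary}

\begin{proof}
Taking the image of an idempotent commutes with base change, and $h$ is defined
over a finitely generated subring of $A$. So we may assume that $A$ is
noetherian. Let $Q$ be a base of the retraction induced over the residue field
of $\pp$. By Nakayama's lemma, $A_a[Q]\to B_a$ is surjective in degree $1$ for
some $a\notin\pp$. It is then surjective in all degrees. We may also assume that
the spectrum of $A_a$ is connected. In each degree we now have a surjection of
finitely generated projective modules. Their ranks agree at $\pp$, hence
everywhere, so the surjection is an isomorphism.
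\end{proof}

\begin{remark}
The proof of Theorem \ref{based} also applies to a normal affine semigroup $S$
with any grading. In that case $j(m)$ lies in $\gp(F)$ and in the cone spanned by
the face $F$, hence in $F$. So the retracts of $k[S]$ are, up to isomorphism, the
rings $k[\rho(F)]$, where $F$ is a face of $S$ and $\rho$ is a degree preserving
idempotent endomorphism of $F$.
\end{remark}

\section{Retractions of codimension one}

We first recall the elementary automorphisms of \cite{BG1}. A nonzero vector
$u\in\ZZ^n$ is a \emph{column vector} of $P\subset\RR^n$ with \emph{base facet}
$F$ if $x+u\in P$ for all $x\in\Lat_P\setminus F$. We regard $u$ as a term of
degree $0$. Let $\lambda:\gp(S_P)\to\ZZ$ be the surjective linear form that
vanishes on $S_F$ and is nonnegative on $S_P$. For $a\in k$, the
\emph{elementary automorphism} $e_u^a$ of $k[P]$ is given by
\[
e_u^a(x)=(1+au)^{\lambda(x)}x,\qquad x\in S_P .
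\]
The elementary automorphisms with base facet $F$ generate a group $\mathbb A(F)$.

We can now state Conjecture B in its precise form \cite[\S5]{BG2}, together with
a description of the conjugating automorphism.

\begin{theorem}\label{codimone}
Let $h$ be a retraction of $k[P]$ of codimension $1$. Then at least one of the
following holds, where $\iota$ denotes a graded embedding into $k[P]$.
\begin{itemize}
\item[(a)] There are a lattice fibration $(P,H,W)$ of codimension $1$ and a toric
automorphism $\tau$ such that $\tau^{-1}h\tau=\iota\circ\rho_{(P,H,W)}$.
\item[(b)] There are a facet $F$ of $P$ and $\alpha\in\mathbb A(F)$ such that
$\alpha^{-1}h\alpha=\iota\circ\pi_F$.
\end{itemize}
\end{theorem}

For algebraically closed $k$ this follows by combining Theorem \ref{based} with
\cite[Theorems 7.2 and 7.3]{BG2}. We give an argument that works over every
field. As in \cite{BG2}, the column vectors are read off from a Newton polytope.
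The next lemma is essentially contained in \cite{BG1}.

\begin{lemma}\label{column}
Let $P\subset\RR^n$ be a lattice polytope and $\lambda:\ZZ^{n+1}\to\ZZ$ a linear
form that is nonnegative and not identically zero on $S_P$. Let
$\phi\in k[\ZZ^{n+1}]$ be nonzero and homogeneous of degree $0$. Suppose that
every term $u$ of $\phi$ satisfies
\[
\lambda(u)=-1\qquad\text{and}\qquad x+\lambda(x)u\in P\quad\text{for all }
x\in\Lat_P .
\]
Then the zero set of $\lambda$ in $P$ is a facet $F$, and
$x\mapsto(1+\phi)^{\lambda(x)}x$ defines an element of $\mathbb A(F)$.
\end{lemma}

\begin{proof}
The map $x\mapsto x+\lambda(x)u$ is a projection of the affine hull of $P$ with
one-dimensional fibers, and it maps $P$ onto $F$. So $F$ is a facet. For
$x\in\Lat_P\setminus F$ the point $x+u$ lies between $x$ and $x+\lambda(x)u$.
Hence $u$ is a column vector with base facet $F$, and $\lambda$ restricts to the
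linear form used in the definition of $e_u^a$.

Denote the substitution $x\mapsto(1+\phi)^{\lambda(x)}x$ by $e_\phi$. If all
terms of $\phi'$ also have $\lambda$-value $-1$, then
$e_\phi(\phi')=\phi'/(1+\phi)$, and therefore $e_\phi e_{\phi'}=e_{\phi+\phi'}$.
Thus, for $\phi=\sum a_uu$, the map $e_\phi$ is the product of the $e_u^{a_u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codimone}]
Take $Q\subset F\subset P$ and $\tau$ from Theorem \ref{based}. Since
$\dim Q=\dim P-1$, either $F=P$, or $F$ is a facet and $Q=F$. In the first case
Theorem \ref{based} gives (a), with $\iota=\tau^{-1}h\tau|_{k[Q]}$.

In the second case $g=(h|_{k[F]})^{-1}h$ is a retraction of $k[P]$ onto $k[F]$.
It suffices to find $\alpha\in\mathbb A(F)$ with $g\alpha=\pi_F$, for then (b)
holds with $\iota=\alpha^{-1}h|_{k[F]}$. If $g$ kills a term, then the surviving
terms form a proper face of $S_P$ containing $S_F$. This forces $g=\pi_F$, and we
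take $\alpha=1$.

Suppose that $g$ kills no term. We may assume $\gp(S_P)=\ZZ^{n+1}$. Put
$M=\gp(S_F)$ and let $K$ be the field of fractions of $k[M]$. Then $g$ extends to
a homomorphism $k[\ZZ^{n+1}]\to K$ which is the identity on $k[M]$. Let
$\lambda$ be the linear form attached to $F$ at the beginning of this section.

We claim that $\Ker(\lambda)=M$. If $\lambda(x)=0$, then $x^d\in M$ for some
$d>0$, and so $(g(x)/x)^d=1$. A root of unity in a rational function field over
$k$ belongs to $k$. Hence $x\in K$, that is, $xf_1=f_2$ with nonzero
$f_1,f_2\in k[M]$. Comparing terms gives $x\in M$.

Choose a term $y$ with $\lambda(y)=1$ and put $\phi=g(y)/y$. For every term $x$
we have $xy^{-\lambda(x)}\in M$, and therefore
\begin{equation}\label{graph}
g(x)=xy^{-\lambda(x)}g(y)^{\lambda(x)}=\phi^{\lambda(x)}x .
\end{equation}
Taking $x\in\Lat_P\setminus F$, we see that a positive power of $g(y)\in K$ lies
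in the normal ring $k[M]$. So $g(y)\in k[M]$. It follows that $\phi$ is a Laurent
polynomial of degree $0$, that all its terms have $\lambda$-value $-1$, and that
$g(\phi)=1$. By \eqref{graph},
\[
x+\lambda(x)\N(\phi)=\N(g(x))\subset F,\qquad x\in\Lat_P .
\]
Lemma \ref{column}, applied to $-\phi$, gives $\alpha\in\mathbb A(F)$ with
$\alpha(x)=(1-\phi)^{\lambda(x)}x$. Since $g(1-\phi)=0$, the map $g\alpha$ kills
the lattice points outside $F$ and fixes those in $F$. Thus $g\alpha=\pi_F$.
\end{proof}

\begin{remark}
It is asked in \cite[\S2]{BG2} whether the conclusions of Conjectures A and B
descend from the algebraic closure of $k$ to $k$. By Theorems \ref{based} and
\ref{codimone} they do.
\end{remark}

\section{Arbitrary homomorphisms}

In codimension $\ge2$ the polytope $P$ may have too few column vectors for a
statement like Theorem \ref{codimone} to hold \cite[Example 5.2]{BG2}. In
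\cite[Example 5.3]{BG2} a particular retraction is factored through an auxiliary
polytope that has the missing column vectors. Such a polytope always exists.

\begin{theorem}\label{normalform}
Let $f:k[P]\to k[Q]$ be a morphism of $\Pol_k$. Then $Q$ is a face of a lattice
polytope $\tilde Q$ such that $f$ is the composite
\[
k[P]\xrightarrow{\ \nu\ }k[\tilde Q]\xrightarrow{\ \alpha\ }k[\tilde Q]
\xrightarrow{\ \pi_Q\ }k[Q]
\]
of a graded monomial homomorphism $\nu$, a product $\alpha$ of elementary
automorphisms, and the face projection.
\end{theorem}

\begin{proof}
Let $Q\subset\RR^n$, and let $G$ be the face of $P$ whose lattice points are those
not killed by $f$. Apply Lemma \ref{ufd} to $f:k[G]\to k[\ZZ^{n+1}]$. The
$\phi_l$ divide homogeneous elements and so are homogeneous. After multiplication
by terms they have degree $0$, that is, $\phi_l\in k[\ZZ^n]$. For $x\in\Lat_G$
the term $\mu(x)$ then has degree $1$, and we view it as a point of $\ZZ^n$.

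We work in $\RR^n\oplus\RR^r$. Let $e_l$ and $\lambda_l$ be the unit vectors and
the coordinate functions of the second summand, and let $Z_l$ be the term of
degree $0$ given by $e_l$. Put
\[
\Pi_l=\conv(\N(\phi_l)\cup\{e_l\}),\qquad
P_x=\mu(x)+\sum_l w_l(x)\Pi_l\quad(x\in\Lat_G),
\]
and let $\tilde Q$ be the convex hull of $Q$ and all the $P_x$. Each $\lambda_l$
is nonnegative on $\tilde Q$, and not identically zero there because $w_l\ne0$.
Since $P_x\cap\RR^n=\N(f(x))\subset Q$, the face of $\tilde Q$ on which all
$\lambda_l$ vanish is $Q$.

For a term $u$ of $\phi_l$ consider the linear map
$y\mapsto y+\lambda_l(y)(u-e_l)$. It fixes $\RR^n$ and the $\Pi_i$, $i\neq l$,
pointwise, and it maps $\Pi_l$ into itself. So it maps $\tilde Q$ into itself.
Lemma \ref{column} now applies to $\lambda_l$ and $\phi_l/Z_l$. It shows that the
substitution $Z_l\mapsto Z_l+\phi_l$ is a product $\alpha_l$ of elementary
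automorphisms of $k[\tilde Q]$.

Set $\alpha=\alpha_1\cdots\alpha_r$ and
\[
\nu(x)=\gamma(x)\mu(x)\prod_l Z_l^{\,w_l(x)}\quad(x\in\Lat_G),\qquad
\nu(x)=0\quad(x\in\Lat_P\setminus G).
\]
For $x\in\Lat_G$ the term of $\nu(x)$ lies in $P_x$, so $\nu$ is a graded
homomorphism $k[P]\to k[\tilde Q]$. The map $\pi_Q\alpha$ substitutes $\phi_l$
for $Z_l$, and hence $\pi_Q\alpha\nu=f$.
\end{proof}

\begin{remark}
The kernel of the retraction in \cite[Example 5.2]{BG2} contains no monomial and
no binomial. For this retraction $\nu$ is therefore injective. Accordingly, the
comment in \cite[\S5]{BG2} that the example is not a ``tame morphism'' has to be
read as excluding monomial embeddings into larger polytopal algebras.
\end{remark}

The tameness conjecture of \cite{BG3}, restated in \cite{Er}, concerns the
following operations on a morphism $f:k[P]\to k[Q]$. Here $Q\subset\RR^n$, and
$z$ denotes the term $(0,\dots,0,1)\in\ZZ^{n+1}$.
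\begin{itemize}
\item A \emph{polytope change} replaces $P$ and $Q$ by isomorphic lattice
polytopes, or replaces $f$ by the induced map $k[P']\to k[Q']$, where
$P'\subset P$ and $f(k[P'])\subset k[Q']$.
\item If $f$ kills no term, it extends to the normalizations. The components of
degree $c$ then give the \emph{homothetic blow-up} $k[cP]\to k[cQ]$.
\item If $g:k[P]\to k[Q]$ is another morphism and $\N(f(x))+\N(g(x))\subset Q$ in
$\RR^n$ for all $x\in\Lat_P$, then the \emph{Minkowski sum} of $f$ and $g$ sends
$x\in\Lat_P$ to $z^{-1}f(x)g(x)$.
\item If $P'$ is a pyramid over $P$ whose apex is its only lattice point outside
$P$, then a \emph{free extension} of $f$ to $k[P']$ sends the apex to an
arbitrary element of $k[Q]_1$.
\end{itemize}
The conjecture is the following statement. It was accompanied by a request for
normal forms, of which Theorem \ref{normalform} provides one.

\begin{theorem}\label{tame}
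Every morphism of $\Pol_k$ can be built from the identity of $k$ by these four
operations and composition.
\end{theorem}

\begin{proof}
Call a morphism \emph{constructible} if it can be built in this way. The maps
$k\to k[Q]$ are constructible by a polytope change. Let $f:k[P]\to k[Q]$ be a
morphism with $P\ne\emptyset$.

Suppose first that $f$ kills no term. After a polytope change we have
$P\subset\RR^d_+$ and $\gp(S_P)=\ZZ^{d+1}$. Factor $f$ as in the proof of Theorem
\ref{normalform}. The map $x\mapsto\gamma(x)\mu(x)z^{-\deg x}$ extends to a
homomorphism from $\ZZ^{d+1}$ to the units of $k[\ZZ^n]$. It is thus a product of
powers of $d+1$ fixed units, whose exponents are the coordinates of $x$. These
coordinates are nonnegative on $S_P$. Including the units among the $\phi_l$, we
get
\[
f(x)=z\prod_l\phi_l^{\,w_l(x)},\qquad x\in\Lat_P,
\]
with nonzero $\phi_l\in k[\ZZ^n]$ and integral affine functions $w_l\ge0$ on $P$.
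Up to a polytope change, $f$ is therefore an iterated Minkowski sum of morphisms
of the form $x\mapsto z\phi^{w(x)}$, all with values in the algebra of one large
cube.

Each of these is constructible. Let
$\Delta=\conv(0,e_1,\dots,e_{d+1})\subset\RR^{d+1}$, and let $C\subset\RR^n$ be a
lattice cube containing $0$ and $\N(\phi)$. Free extensions produce the morphism
$k[\Delta]\to k[C]$ that sends $e_{d+1}$ to $z\phi$ and the other vertices to
$z$. It kills no term. Its blow-up $k[c\Delta]\to k[cC]$ sends a lattice point
with last coordinate $m$ to $z\phi^m$. For large $c$ the map
$x\mapsto(x,w(x))$ identifies $P$ with a lattice subpolytope of $c\Delta$, and a
polytope change yields $x\mapsto z\phi^{w(x)}$. Hence every morphism that kills
no term is constructible.

An arbitrary morphism is a face projection $\pi_G$ followed by a morphism that
kills no term. Choose an integral affine function $w\ge0$ on $P$ that vanishes
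exactly on $G$, and an integer $c\ge\max_Pw$. Let $Y$ be the variable of the new
coordinate of $P\times[0,c]$. Up to a polytope change, $\pi_G$ is the composite
\[
k[P]\longrightarrow k[P\times[0,c]]\longrightarrow k[P]
\]
of $x\mapsto(Y-1)^{w(x)}x$ and $Y\mapsto1$. Neither map kills a term, so $\pi_G$
is constructible as well.
\end{proof}

\end{document}
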